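\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{appprop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}
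\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dg}{\check{\mathfrak g}}
\newcommand{\dG}{\check G}
\newcommand{\dT}{\check T}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cn}{\mathrm{cn}}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Geometric Satake for elliptic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

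\begin{abstract}
We give a Langlands dual description of the spherical Hecke category of a group $G$ with coefficients in genuine equivariant elliptic cohomology. This category is the generic fibre of a canonical monoidal family, with the Bott class as parameter. We identify the special fibre with the category of perfect complexes on a stack of semistable bundles on the elliptic curve.

For $GL_n$ the result holds over $\mathrm{TMF}$ at all primes. For simply connected, simply laced $G$ it holds after inverting the primes which are not very good. For the remaining simply connected simple groups we prove it over $\C$. There the dual stack parametrizes topologically nontrivial bundles for a larger simply laced group, of type $D_{2n}$, $D_{n+2}$, $E_7$, $E_6$ when $G$ has type $B_n$, $C_n$, $F_4$, $G_2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

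Let $G$ be a complex reductive group with dual group $\dG$ and affine Grassmannian $\Gr$. The derived geometric Satake equivalence of Bezrukavnikov and Finkelberg \cite{BF} identifies the monoidal category of $G[[t]]$-equivariant constructible complexes on $\Gr$, with complex coefficients, with $\Perf(\dg^*[2]/\dG)$. A Lie algebra appears because circle-equivariant singular cohomology is governed by the additive group. If that group is replaced by an elliptic curve $E$, the work of Grojnowski \cite{Gro} and Ginzburg--Kapranov--Vasserot \cite{GKV} suggests that the adjoint quotient should become a stack of semistable bundles on $E$.

To see the whole curve rather than its formal group, one needs \emph{genuinely} equivariant coefficients. Gepner and Meier \cite{GM} constructed the cohomology theory, following Lurie. Konovalov and Prikhodko \cite{KP} constructed the corresponding tempered local systems for compact Lie groups. On the affine Grassmannian, Devalapurkar \cite{Dev} has described the \emph{locally constant} sheaves in terms of the open substack of regular bundles. The question of this paper is the Satake problem itself: what is the dual description of \emph{all} spherical sheaves with elliptic coefficients?

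The answer differs from the classical one in two ways. First, an elliptic spectrum is not a $\Z$-algebra unless it is rational. An integral statement must therefore take the form of a degeneration, as in \cite{Dev}. Second, if $G$ is not simply laced, the dual stack is built from a group larger than $\dG$.

\subsection{Main constructions and results}

Let $R$ be an even, weakly $2$-periodic $E_\infty$-ring with an oriented elliptic curve. Put $k=\pi_0R$ and let $E$ be the underlying curve over $k$. We work in one of three situations.
\begin{enumerate}
\item[(I)] $G=GL_n$, and $N=1$.
\item[(II)] $G$ is simple, simply connected and simply laced. We put $N=n,2,6,6,30$ in types $A_{n-1},D_n,E_6,E_7,E_8$.
\item[(III)] $G$ is simple, simply connected and not simply laced, and $R=\C[\beta^{\pm1}]$.
\end{enumerate}
In (I) and (II) we assume that $k$ is smooth over $\Z[1/N]$ or over a field of characteristic zero. This includes all affine \'etale charts of $\mathcal M_{\mathrm{ell}}[1/N]$. In (III) the curve is any complex elliptic curve.

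The \textbf{dual stack} $\cY$ is defined as follows. In (I) it is the stack of semistable vector bundles of rank $n$ and degree $0$ on $E$. In (II) it is the stack of semistable $G$-bundles, rigidified by the centre of $G$. In (III) let the simply connected group $H$ and the integer $r$ be given by the table
\[
\begin{array}{c|cccc}
G&B_n&C_n&F_4&G_2\\\hline
H&D_{2n}&D_{n+2}&E_7&E_6\\
r&2&2&2&3
\end{array}
\]
In each case there is a standard dual pair $\dg\times\mathfrak{sl}_r\subset\mathfrak h$, with
\begin{equation}\label{eq:pair}
\mathfrak h=\dg\ \oplus\ (V_0\otimes\mathfrak{sl}_r)\ \oplus\ \mathfrak{sl}_r .
\end{equation}
Here $V_0$ is the irreducible $\dg$-module whose nonzero weights are the short roots. Thus $PGL_r$ acts on $H$. Let $\mathcal H$ be the group scheme over $E$ obtained by twisting $H$ by a stable bundle of rank $r$ and degree $1$. Then $\cY$ is the stack of semistable $\mathcal H$-torsors, rigidified by the centre of $H$.

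In all cases there is a characteristic map $\chi\colon\cY\to\fM$ with a section $\kappa$. Here $\fM$ is $\Sym^nE$ in (I) and a weighted projective stack otherwise. For a small affine \'etale $U\to\fM$ we write $\cY_U=\cY\times_\fM U$. We construct a monoidal stable category $\Sph(U)$ of \textbf{spherical sheaves} on $\Gr$ with elliptic coefficients, localized at $U$ (Definition~\ref{def:sph}). It is generated by the extensions by zero of the constant sheaves on the $G[[t]]$-orbits.

\begin{thmx}\label{thm:A}
In each of the cases \textup{(I)}, \textup{(II)}, \textup{(III)} there is a canonical \'etale sheaf $U\mapsto\Sph^\cn(U)$ of monoidal $\tau_{\ge0}R$-linear stable categories on $\fM$. There are monoidal equivalences, natural in $U$,
\[
\Sph^\cn(U)\otimes_{\tau_{\ge0}R}R\simeq\Sph(U),\qquad
\Sph^\cn(U)\otimes_{\tau_{\ge0}R}k\simeq\Perf(\cY_U).
\]
The second equivalence takes global cohomology on $\Gr$ to pullback along $\kappa$.
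\end{thmx}

This follows from a more concrete statement. Let $P_X\in\Sph(U)$ be the direct image of the constant sheaf from a variety $X\to\Gr$ of Bott--Samelson type (Definition~\ref{def:test}). Let $\Par(U)$ be the category of retracts of such objects. We call a vector bundle on $\cY_U$ \textbf{tilting} if near every closed point it is a retract of a bundle coming from a tilting module for the connected automorphism group (Definition~\ref{def:tilt}).

\begin{thmx}\label{thm:B}
The category $\Par(U)$ generates $\Sph(U)$, and its mapping spectra are even and weakly periodic. Its homotopy category is monoidally equivalent to the category of tilting bundles on $\cY_U$, by a functor $P_X\mapsto\cV_X$. Tilting bundles have no higher $\Ext$ groups on $\cY_U$ and generate $\Perf(\cY_U)$.
\end{thmx}

\begin{corx}\label{cor:C}
In cases \textup{(I)} and \textup{(II)} these equivalences glue over $\mathcal M_{\mathrm{ell}}[1/N]$. In the resulting spherical category over $\mathrm{TMF}[1/N]$, the descent spectral sequence has the form
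\[
H^s(\cY,\cV_X^\vee\otimes\cV_Y\otimes\omega^{t})\Longrightarrow\pi_{2t-s}\Hom(P_X,P_Y),
\]
where $\cY$ is formed for the universal elliptic curve.
\end{corx}

An example explains the table. Near a point of $\fM$, spherical sheaves for $G$ look like ordinary spherical sheaves for the connected centralizer of two commuting elements. For $G=Sp_{2n}$ this centralizer can be $Sp_{2a}\times Sp_{2b}\times Sp_{2c}\times Sp_{2d}$, with one factor for each point of $E[2]$. Its dual group is $SO_{2a+1}\times SO_{2b+1}\times SO_{2c+1}\times SO_{2d+1}$. This group lies naturally in $SO_{2n+4}$ rather than in $\dG=SO_{2n+1}$.

\subsection{Relation to other work}

The closest work is Devalapurkar's \cite{Dev}. For simply laced $G$ he degenerates the category of equivariant local systems on $\Gr$. After base change to an algebraically closed field, he identifies the special fibre with sheaves on the regular locus. (His equivariance differs from ours by an isogeny.) In characteristic zero he also embeds the bundles coming from representations of $\dG$ in this special fibre, and describes the image outside type $E_8$. The form of Theorem~\ref{thm:A} is taken from his paper, and Proposition~\ref{prop:J} is an integral version of his computation. What we add is the passage to constructible sheaves and to the whole stack, integral coefficients, and case (III).

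For ordinary cohomology, the equivariant homology of $\Gr$ was computed by Ginzburg \cite{Gi2}, Bezrukavnikov--Finkelberg--Mirkovi\'c \cite{BFM} and Yun--Zhu \cite{YZ}. The strategy of comparing both sides with representations of the regular centralizer is that of \cite{BF}. Its modular form is due to Riche \cite{Ri}. We use these ideas, and the relation between parity sheaves and tilting modules \cite{JMW2,MR}. For $K$-theory see Cautis--Kamnitzer \cite{CK} and Eberhardt--Eteve \cite{EE}.

The section $\kappa$ is due to Friedman--Morgan \cite{FM}, and to Davis \cite{Dav} over a general base. It is known that topologically nontrivial bundles have non-simply laced relative Weyl groups \cite{BoFM,FM,Fr}. To our knowledge their role as Satake duals is new. Charts like ours are studied by Fr\u a\c til\u a--Gunningham--Li \cite{FGL}. The substitute for the logarithm which we use in mixed characteristic goes back to Bardsley--Richardson \cite{BR}.

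From \cite{KP} we take the K\"unneth formula, the Thom modules and the completion theorem for tori. Its authors announce a general theory of tempered sheaves. We use instead a direct model adapted to $\Gr$, and we do not compare the two.

\subsection{Future directions}

We do not prove that the family of Theorem~\ref{thm:A} is constant when $R$ is rational. This would be the analogue of the formality theorem of \cite{BF}. We also leave open the primes dividing $N$, an integral form of case (III), and equivariance for loop rotation.

\subsection{Outline of the paper}

Section~\ref{sec:dual} shows that $\cY$ is \'etale locally an adjoint quotient of a Lie algebra. Section~\ref{sec:ell} shows that in the same coordinates elliptic cohomology agrees with singular cohomology. Section~\ref{sec:sph} constructs $\Sph$ and computes maps between the objects $P_X$. Section~\ref{sec:comp} proves the theorems. Appendix~\ref{app} recalls the results we need about ordinary coefficients.

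Categories are $\infty$-categories, and small stable categories are idempotent complete. The word \emph{generate} refers to thick subcategories. A module over a ring spectrum is \emph{finite projective} if it is a retract of a finite sum of unshifted copies of the ring.

\section{The dual stack}\label{sec:dual}

In this section we describe $\cY$ locally over its moduli space. The main results are Corollaries~\ref{cor:chart} and~\ref{cor:reg}.

Let $T\subset G$ be a maximal torus, with cocharacter lattice $\Lambda$, roots $\Phi$ and Weyl group $W$. We use the same letters for split forms over $k$. The dual torus $\dT$ has character lattice $\Lambda$. Give $\Lambda$ the invariant form for which short coroots have square length $2$; for $GL_n$ take the standard form. This form is perfect over $k$, and identifies $\ft=\Lambda\otimes k$ with $\Lie\dT$. Put
\[
S=E\otimes\Lambda,\qquad M=S/W,\qquad D_\alpha=\ker(\alpha\colon S\to E),\qquad S^\circ=S\smallsetminus\textstyle\bigcup_\alpha D_\alpha .
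\]
The fixed scheme of $w\in W$ on $S$ is flat over $k$, of relative codimension equal to the rank of $w-1$. For a reflection $s_\alpha$ it is $D_\alpha$, because $\alpha^\vee$ is primitive. Likewise $D_\alpha\cap D_\beta$ has relative codimension $2$ if $\beta\ne\pm\alpha$.

For a point $x$ of $S$ put $\Phi_x=\{\alpha: x\in D_\alpha\}$, so that $\Z\Phi_x\cap\Phi=\Phi_x$. Let $W_x^0$ be the Weyl group of $\Phi_x$. Let $W_x\supset W_x^0$ be the stabilizer of a geometric point over $x$. Let $G_x\subset G$ be the connected subgroup containing $T$ with roots $\Phi_x$. Write $\dG_x$ for its dual group, $\dg_x$ for the Lie algebra of $\dG_x$, and $\fc_x=\ft/W_x^0$.

\subsection{Semisimple bundles}

We identify $E$ with $\mathrm{Pic}^0E$ and write $\mathcal L_a$ for the line bundle corresponding to $a\in E$.

\begin{lem}\label{lem:ss}
There is a $W$-equivariant gerbe $\cY_T\to S$ banded by $\dT$, and a $W$-invariant morphism $\cY_T\to\cY$, with the following properties. Let $\xi_x\in\cY$ be the image of a geometric point $x$.
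\begin{enumerate}
\item The bundle $\ad\xi_x$ is a sum of line bundles of degree zero.
\item The automorphism group of $\xi_x$ in $\cY$ is smooth, with identity component $\dG_x$. The normalizer of $\dT$ in it is an extension of $W_x$ by $\dT$.
\item We have $\xi_x\cong\xi_y$ if and only if $y\in Wx$.
\end{enumerate}
\end{lem}

\begin{proof}
In cases (I) and (II) let $\cY_T$ be the stack of $T$-bundles of degree zero. In (II) we rigidify it by the centre $Z(G)$. The bijection $\alpha\mapsto\alpha^\vee$ then identifies $T/Z(G)$ with $\dT$ and $G_x/Z(G)$ with $\dG_x$. In (I) we have $G_x=\dG_x$.

We have $\ad\xi_x=(\ft\otimes\cO)\oplus\bigoplus_\alpha\mathcal L_{\alpha(x)}$. The automorphism group of the $G$-bundle contains $G_x$ and has Lie algebra $H^0(\ad\xi_x)=\Lie G_x$. So it is smooth, with identity component $G_x$. An isomorphism $\xi_x\cong\xi_y$ which normalizes $T$ permutes the weight summands of all associated bundles through an element $w\in W$. It exists exactly when $y=wx$. Every isomorphism can be adjusted to normalize $T$, by conjugacy of maximal tori. This gives (2) and (3).

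In case (III) let $T'\subset H$ be the torus corresponding to a Cartan subalgebra of $\dg$. Let $L$ be its centralizer. By \eqref{eq:pair}, $T'$ is the connected centre of $L$, and the derived group is $SL_r^m$. Here $m=n,2,3,2$ in the order of the table; these are the Levi subgroups listed in \cite{Fr}. The torus $Z(L)/Z(H)$ has as character lattice the span of the weights of $T'$ in $\mathfrak h$. This is the root lattice $\Lambda$ of $\dg$, so the torus is $\dT$. The cocharacter lattice of $L/[L,L]$ is the orthogonal projection of the coroot lattice of $H$. Since $H$ is simply laced, its invariant form identifies this lattice with $\Lambda$ as well.

Let $\cY_T$ be the rigidified stack of semistable torsors of degree zero under the twisted form of $L$. By Atiyah's classification, a stable bundle of rank $r$ and degree prime to $r$ is determined by its determinant and has only scalar automorphisms. Hence the determinant makes $\cY_T$ a $\dT$-gerbe over $E\otimes\Lambda=S$. The group $N_H(L)/L$ contains $W$ and acts faithfully by isometries of the root system of $\dg$. So it equals $W$.

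Write $x$ as the image of $y$ under the isogeny $E\otimes X_*(T')\to S$. The endomorphism bundle of a stable bundle of rank $r$ and degree $1$ is $\bigoplus_{b\in E[r]}\mathcal L_b$. So \eqref{eq:pair} gives (1). It also shows that the summand of $\ad\xi_x$ whose weight is a root $a$ of $\dg$ is
\[
\mathcal L_{a(y)}\quad(a\text{ long}),\qquad\bigoplus_{b\in E[r]}\mathcal L_{a(y)+b}\quad(a\text{ short}).
\]
The weight zero summand has only $\Lie\dT$ as sections.

Long root spaces of $\dg$ are root spaces of $\mathfrak h$. Thus $(a,a)$ is $2$ for long $a$ and $2/r$ for short $a$, in the form induced from $H$. The root $\alpha$ of $G$ with $\alpha^\vee=a$ is $2(a,-)/(a,a)$. Therefore $\alpha(x)=a(y)$ if $a$ is long, and $\alpha(x)=r\,a(y)$ if $a$ is short. In both cases the weight $a$ occurs in $H^0(\ad\xi_x)$ exactly when $\alpha(x)=0$, and then once. The bundle $\xi_x$ is polystable, so its automorphism group is reductive. We have just shown that the identity component has the root datum of $\dG_x$. The remaining assertions follow as before, with $L$ in place of $T$.
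\end{proof}

\subsection{Slices}

We use adequate moduli spaces \cite{Al} and Luna's fundamental lemma in the following form \cite[Theorem 3.14]{AHR}. Let $f$ be a morphism of stacks with adequate moduli spaces which is \'etale and representable near a point $y$. Suppose that $y$ and $f(y)$ are closed in their fibres, and that $f$ identifies their stabilizers. Then, over a neighbourhood of the image of $y$, the map $f$ is the base change of an \'etale map of moduli spaces.

\begin{prop}\label{prop:slice}
The adequate moduli space of $\cY$ is $M$. Let $x\in S$ be a closed point and put $\pi=W_x/W_x^0$. There exist an affine $W_x$-scheme $S'$ with a fixed point $x'$, and equivariant \'etale maps
\[
S\longleftarrow S'\xrightarrow{\ q\ }\ft
\]
taking $x'$ to $x$ and to $0$, with the following properties. Put $U=S'/W_x^0$.
\begin{enumerate}
\item The maps $U\to\fc_x$ and $U/\pi\to M$ are \'etale, and $S'=\ft\times_{\fc_x}U$.
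\item The preimage of $D_\alpha$ in $S'$ is defined by $\alpha\circ q$ if $\alpha\in\Phi_x$. Otherwise it is empty.
\item For an extension $Z$ of $\pi$ by $\dG_x$ we have
\[
\cY\times_M(U/\pi)\cong[(\dg_x\times_{\fc_x}U)/Z].
\]
The restriction of $\cY_T\to\cY$ to $S'$ corresponds to the map $[S'/\dT]\to[\dg_x/Z]$ given by $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider first (I) and (II). Let $V$ be the standard representation in type $A$ and the full spin representation in type $D_n$. In types $E_6,E_7,E_8$ take the representation of dimension $27,56,248$. These are faithful, with Dynkin indices $1,2^{n-2},6,12,60$. So the trace form of $V$ is perfect on $\fg$ over $k$. It is then perfect on $\Lie G_x=\dg_x$, and we have an orthogonal projection $\mathrm{pr}\colon\End V\to\dg_x$.

For a reductive subgroup $G'\subset GL(V)$ let $G'_E$ classify $G'$-bundles, trivialized at the origin, whose associated vector bundle is semistable of degree $0$. It is smooth over $k$. The Fourier--Mukai transform identifies $GL(V)_E$ with the scheme of $\cO_E$-module structures on $V$, which is affine over $\Sym^{\dim V}E$. Reductions to $G'$ are sections of an affine scheme over $E$. Hence $G'_E$ is also affine over $\Sym^{\dim V}E$.

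A semistable $G$-bundle has a Borel reduction of degree zero \cite{Dav}, so its associated vector bundle is semistable. The converse follows from the Harder--Narasimhan reduction. Thus $\cY=[G_E/\dG]$, and this has a separated adequate moduli space $M'$. The point $\xi_x$ is closed, since the orbit of a point fixed by a maximal torus is closed in an affine variety.

The residue fields at closed points of $k$ are perfect. After an \'etale extension of $k$ we may therefore assume that $x$ is rational over its image in $\Spec k$, and that $E$ has a nowhere vanishing invariant differential $\eta$. Let $\Sigma\subset E$ be the finite set of points $\lambda(x)$, where $\lambda$ is a weight of $V$. Choose a function $z$ on an affine neighbourhood of $\Sigma$ such that $z=0$ and $dz=\eta$ at each point of $\Sigma$. Let $B\subset(G_x)_E$ be the affine open subscheme where $V$ is supported in this neighbourhood. On $B$ the function $z$ acts by an endomorphism $z_V$ of $V$. Put
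\[
q=\mathrm{pr}(z_V)\colon B\longrightarrow\dg_x .
\]
Let $Z\subset\dG$ be generated by $\dG_x$ and the preimage of $W_x$. We obtain representable maps
\begin{equation}\label{eq:roof}
\cY\longleftarrow[B/Z]\xrightarrow{\ q\ }[\dg_x/Z].
\end{equation}

The left map is \'etale at $\xi_x$, because $\bigoplus_{\alpha\notin\Phi_x}\mathcal L_{\alpha(x)}$ has no cohomology. The tangent space of $B$ at $\xi_x$ is $\dg_x\otimes H^1(E,\cO)=\dg_x\otimes\Lie E$. The vector $u\otimes v$ deforms the action of a function $f$ on the summand of $V$ supported at $a\in\Sigma$ to $f(a)+\epsilon\,df_a(v)\,u$. Hence $dq(u\otimes v)=\eta(v)u$. So $q$ is \'etale at $\xi_x$, and $q(\xi_x)=0$. Both maps preserve the stabilizer, by Lemma~\ref{lem:ss}. Let $S'$ be the preimage of $B$ in $S=T_E$. Then $q$ maps $S'$ equivariantly to $\ft$, and this map is \'etale at $x$.

In case (III) the stack $\cY$ has a projective good moduli space $M'$, by Ramanathan's construction. We obtain \eqref{eq:roof} as follows. Let $A$ be the automorphism group of the $\mathcal H$-torsor $\xi_x$, and put $Z=A/Z(H)$. Take a faithful representation $V$ of $A$, and a small invariant affine neighbourhood $B$ of the trivial bundle in $A^0_E$. Define $q$ as before, with $\Sigma=\{0\}$. Map $B$ to $\cY$ by twisting $\xi_x$. This is \'etale at the trivial bundle, because $\Lie A\otimes\cO\to\ad\xi_x$ is an isomorphism on cohomology by Lemma~\ref{lem:ss}(1). For $S'$ take a neighbourhood of $0$ in $E\otimes X_*(T')$. It maps to $S$ by the isogeny followed by translation by $x$.

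In all cases Luna's lemma applies to both maps in \eqref{eq:roof}. The moduli space of $[\dg_x/Z]$ is $\ft/W_x$, by (A1) of Appendix~\ref{app}. An equivariant map for a finite group which is \'etale at a fixed geometric point is, near that point, the base change of an \'etale map of quotients. After shrinking $S'$, it follows that $S'/W_x$ is \'etale over each of $\ft/W_x$, $M$ and $M'$. This proves (1), and (3) with $M'$ in place of $M$. It also shows that the fixed schemes of $s_\alpha$ on $S$ and on $\ft$ have the same preimage in $S'$, which gives (2).

Finally, $M\to M'$ is \'etale by the above, and it is proper. It is injective on geometric points by Lemma~\ref{lem:ss}(3). The fibres of $\cY$ over $k$ are connected, so this map is an isomorphism.
\end{proof}

\subsection{The characteristic map}

We need the following known result.

\begin{thm}[Friedman--Morgan, Davis]\label{thm:FM}
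There is a smooth separated Deligne--Mumford stack $\fM$ over $k$ and a morphism $\kappa\colon\fM\to\cY$ such that the composite $\fM\to M$ is a coarse moduli space. This composite is an isomorphism outside a closed subset of codimension at least $2$.
\end{thm}

In case (I), $\fM=\Sym^nE$ and $\kappa$ sends a divisor $D$ to the Fourier--Mukai transform of $\cO_D$. Case (II) is \cite[Theorems 1.0.1 and 1.0.7, Remark 1.0.8]{Dav}, which is proved over any regular base, including $\mathcal M_{\mathrm{ell}}$. There $\fM$ is a weighted projective stack whose weights are the coroot integers. They are invertible in $k$, and they remain coprime if any one is omitted.

Case (III) is the main theorem of \cite{FM} for the group $H/\mu_r$, where $\mu_r$ is the centre of $SL_r$. Their moduli space is our $M$, because twisting by a $\mu_r$-bundle does not change the determinant of an $L$-bundle. Their family consists of the extensions of a fixed bundle for the Levi factor $L'$ of a maximal parabolic. It is equivariant for $Z(L')$, so its quotient by $Z(L')/Z(H)=\Gm$ maps to $\cY$. In the order of the table the weights are $(1,1,1,2,\dots,2)$, $(1,\dots,1)$, $(1,1,2,2,3)$ and $(1,1,2)$.

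\begin{lem}\label{lem:purity}
Let $\mathfrak N\to M_1$ be the coarse space of a separated Deligne--Mumford stack, and suppose it is an isomorphism outside a closed subset $C$. Let $\mathcal X$ be a regular algebraic stack. A morphism $\mathcal X\to M_1$ lifts uniquely to $\mathfrak N$ if the preimage of $C$ has codimension at least $2$.
\end{lem}

\begin{proof}
\'Etale locally on $M_1$ we have $\mathfrak N=[U/\pi]$, with $U$ affine and $\pi$ finite. Away from the preimage of $C$ we are given a $\pi$-torsor with an equivariant map to $U$. The torsor extends uniquely by purity of the branch locus. The map extends uniquely by normality.
\end{proof}

In particular $S\to M$ lifts to a $W$-invariant map $S\to\fM$. This map is finite, hence flat, as both sides are regular of the same dimension. Write $S_U=S\times_\fM U$.

\begin{cor}\label{cor:chart}
The map $\cY\to M$ lifts uniquely to $\chi\colon\cY\to\fM$, and $\chi\kappa=\mathrm{id}$. In the notation of Proposition~\ref{prop:slice}, $U$ is \'etale over $\fM$, and
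\[
\cY_U\cong[\dg_x/\dG_x]\times_{\fc_x}U .
\]
After shrinking $U$, the scheme $S_U$ is the disjoint union of the translates $wS'$, for $w\in W/W_x^0$.
\end{cor}

\begin{proof}
Since $\dg_x\to\fc_x$ is flat, Lemma~\ref{lem:purity} applies to $\cY\to M$. Uniqueness gives $\chi\kappa=\mathrm{id}$.

Every reflection in $W_x$ lies in $W_x^0$. So $\pi$ acts freely on the regular scheme $U$ outside codimension $2$. The lemma, applied in both directions, gives $[U/\pi]\cong\fM\times_M(U/\pi)$, compatibly with the maps from $\cY$. This proves the formula for $\cY_U$.

The map $S'\to S_U$ is finite and \'etale. The point $x'$ is the only geometric point of $S'$ over its image in $U$. Thus after shrinking $U$ the map is an open and closed immersion. Its translates exhaust $S_U$ and are distinct, because $W$ acts simply transitively on a generic fibre of $S_U\to U$.
\end{proof}

We call $(U,S',q)$ a \textbf{chart at $x$}. Let $\cY^\reg$ be the smooth locus of $\chi$, and let $J$ be the automorphism group scheme of $\kappa$ over $\fM$.

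\begin{cor}\label{cor:reg}
The complement of $\cY^\reg$ has codimension at least $2$. The group $J$ is smooth, affine and commutative, and $\kappa$ identifies $\cY^\reg$ with the classifying stack $BJ$ over $\fM$. The map $\cY_T\to\cY$ induces a $W$-equivariant isomorphism $J\times_\fM S^\circ\cong\dT\times S^\circ$.
\end{cor}

\begin{proof}
The differential of $\chi$ is surjective along any section, so $\kappa$ lands in $\cY^\reg$. By Corollary~\ref{cor:chart}, the other assertions reduce to (A1).
\end{proof}

\section{Equivariant elliptic cohomology}\label{sec:ell}

In this section we compare elliptic and singular cohomology in a chart. We then construct a version of equivariant elliptic cohomology which is local on $\fM$.

Let $K\subset G$ be a maximal compact subgroup. In topological statements $T$ also denotes its maximal torus. All our spaces are equivariant semialgebraic sets. Such a space has the homotopy type of a finite equivariant complex, and each orbit has a basis of invariant neighbourhoods which deformation retract onto it \cite{PaSu}.

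\subsection{Tori}

For a closed subgroup $A\subset T$ let $\mathsf S_A$ be the spectral scheme of homomorphisms from the Pontryagin dual of $A$ to the oriented curve. The scheme underlying $\mathsf S=\mathsf S_T$ is $S$. A finite $T$-complex $X$ has elliptic cohomology $\cE_T(X)$, a quasi-coherent $E_\infty$-algebra on $\mathsf S$. We have $\cE_T(T/A)=\cO_{\mathsf S_A}$, and inflation along a surjection of tori corresponds to pullback \cite{GM}. We use three facts.
\begin{enumerate}
\item[(T1)] $\cE_T(X\times Y)\simeq\cE_T(X)\otimes\cE_T(Y)$.
\item[(T2)] The reduced cohomology of a complex representation sphere is an even line bundle. For a root $\alpha$ its $\pi_0$ is the ideal of $D_\alpha$.
\item[(T3)] For $T=U(1)$, the completion of $\cE_T(X)$ along the zero section is the $R$-cohomology of the Borel construction.
\end{enumerate}
Indeed, by \cite[Theorem C]{KP} the tempered local systems on $BT$ are the quasi-coherent sheaves on $\mathsf S$. Then (T1) follows from the projection formula and the dualizability of orbits \cite[\S\S5.6, 6.2]{KP}. For (T2) and (T3) see \cite[\S6.1 and Theorem B]{KP}. Put $\Ell_T(X)=\pi_0\cE_T(X)$.

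\begin{defn}
A projective $T$-variety is \textbf{paved} if it has a filtration by closed invariant subvarieties whose successive differences are isomorphic to sums of root characters.
\end{defn}

For paved $X$ the sheaf $\cE_T(X)$ is even, and $\Ell_T(X)$ is a vector bundle. By (T2), the restriction map $\Ell_T(X)\to\cO_S^{X^T}$ is injective and is an isomorphism over $S^\circ$. The same holds for singular equivariant cohomology $H_T^*(X)$, regarded as a sheaf on $\ft$. Put $X_x=X^{A_x}$, where $A_x=\bigcap_{\alpha\in\Phi_x}\ker\alpha$. This variety is again paved.

\begin{lem}\label{lem:lattice}
Let $(U,S',q)$ be a chart at $x$ and let $X$ be paved. Then
\[
\Ell_T(X)|_{S'}=q^*H_T^*(X_x;k)
\]
as submodules of $\cO_{S'}^{X^T}$. In particular this identification respects products and pullbacks.
\end{lem}

\begin{proof}
Both sides are vector bundles on a regular scheme. So it is enough to compare them at a point $\zeta$ of codimension at most $1$. If $\zeta$ lies on no $D_\alpha$, both are the whole module, by Proposition~\ref{prop:slice}(2).

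Otherwise $\zeta$ has characteristic zero and lies on $D_\alpha$ for exactly one pair $\pm\alpha\in\Phi_x$. The Euler classes of the other roots are units at $\zeta$. Arguing cell by cell, we may replace both $X$ and $X_x$ by $X'=X^{\ker\alpha}$. The torus acts on $X'$ through $\alpha\colon T\to U(1)$. Let
\[
I=H^*_{U(1)}(X';\Q)\subset\Q[u]^{X^T}.
\]
By (T3) and the Chern character, the completed stalk of the left side at $\zeta$ is spanned by the image of $I$. Here $u$ is sent to the pullback along $\alpha$ of a logarithm of the formal group of $E$. The completed stalk of the right side is also spanned by the image of $I$, with $u$ sent to $\alpha\circ q$. Both elements are uniformizers. Since $I$ is spanned by homogeneous elements, its span does not depend on the uniformizer.
\end{proof}

\subsection{Localization over \texorpdfstring{$\fM$}{M}}

Call a closed subgroup of $K$ \textbf{toral} if it is conjugate to a subgroup of $T$. Two embeddings of a group in $T$ which are conjugate in $K$ are conjugate under $W$. Hence, for an affine open $M_0\subset M$, the sections of $\cO_{\mathsf S_A}$ over the preimage of $M_0$ form a presheaf of $E_\infty$-rings on the toral orbits $K/A$. Let $\cE_{M_0}$ be its right Kan extension to $K$-spaces. For a finite $T$-complex $Y$, the ring $\cE_{M_0}(K\times_TY)$ consists of the sections of $\cE_T(Y)$ over $M_0$.

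\begin{lem}\label{lem:nerve}
The cosimplicial ring $B^\bullet=\cE_{M_0}((K/T)^{\bullet+1})$ is even. Its $\pi_0$ is the ring of functions on the \v Cech nerve of $S\to\fM$ over $M_0$.
\end{lem}

\begin{proof}
The flag variety $K/T$ is paved, and $(K/T)_x$ is a union of $|W/W_x^0|$ flag varieties of $G_x$. The torsion primes of $G_x$ are invertible in $k$. So each of these components has equivariant cohomology $\cO(\ft\times_{\fc_x}\ft)$ \cite{Dem}. By Lemma~\ref{lem:lattice} and Corollary~\ref{cor:chart}, $\Ell_T(K/T)$ and $\cO_{S\times_\fM S}$ are the same subsheaf of $\cO_S^W$. Higher degrees follow from (T1). The cosimplicial structure maps agree, because the rings in degree $n$ embed in the functions on $S\times W^n$.
\end{proof}

\begin{construction}
An affine \'etale $U\to\fM$ is \textbf{small} if it lies over an affine open $M_0\subset M$. From now on $U$ is small. The \v Cech nerve of $S_U\to U$ is \'etale over $\Spec\pi_0B^\bullet$. So it lifts uniquely to a cosimplicial $B^\bullet$-algebra $B_U^\bullet$ \cite[Theorem 7.5.0.6]{HA}. For a finite $K$-complex $X$ put
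\[
\cE_U(X)=\Tot\bigl(\cE_{M_0}(X\times(K/T)^{\bullet+1})\otimes_{B^\bullet}B_U^\bullet\bigr),\qquad R_U=\cE_U(\mathrm{pt}).
\]
This does not depend on $M_0$. Extend $\cE_U$ to all $K$-spaces by sending colimits to limits, and put $\Ell_U=\pi_0\cE_U$. By flat descent $R_U$ is even and weakly periodic, with $\pi_0R_U=\cO(U)$.
\end{construction}

\begin{lem}\label{lem:levi}
Let $L\subset K$ be the centralizer of a subtorus of $T$; we allow $L=K$. Then $\cE_U(K/L)$ is even, and its map to $\cE_U(K/T)=B_U^0$ is faithfully flat. For a finite $L$-complex $F$ we have
\[
\cE_U(K\times_LF)\otimes_{\cE_U(K/L)}B_U^0\simeq\Gamma(S_U,\cE_T(F)).
\]
Consequently $F\mapsto\cE_U(K\times_LF)$ takes products to tensor products over $\cE_U(K/L)$.
\end{lem}

\begin{proof}
If $X=K\times_TY$, the cosimplicial object defining $\cE_U(X)$ is split. This gives $\cE_U(X)=\Gamma(S_U,\cE_T(Y))$. It follows that $\cE_U(X)=\Tot\cE_U(X\times(K/T)^{\bullet+1})$ for every $X$. Thus $\cE_U$ inverts maps which are equivalences on the fixed points of toral subgroups.

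A subgroup $A\subset L$ which is toral in $K$ is toral in $L$. Indeed, $A$ is central in its connected centralizer, so it lies in every maximal torus of that centralizer. One such torus contains the connected centre of $L$. Therefore
\[
\cE_U(K\times_LF)=\Tot\Gamma\bigl(S_U,\cE_T(F\times(L/T)^\bullet)\bigr).
\]
For $F$ a point, (T1) shows that $\pi_0$ of this cosimplicial ring defines a finite locally free groupoid on $S_U$. This groupoid is closed in $S_U\times_US_U$, because $L/T$ is a Schubert variety in $K/T$. So it is an equivalence relation, and its quotient is affine. For general $F$ the cosimplicial module is cartesian by (T1). All assertions now follow from faithfully flat descent.
\end{proof}

\begin{rem}
Gepner and Meier extend from all abelian subgroups rather than from toral ones. This makes no difference for our groups. An abelian subgroup which is topologically generated by two elements is toral, since $\pi_1K$ is torsion free. For any other abelian $A$, the scheme $\mathsf S_A$ is covered by finitely many $\mathsf S_{A'}$ with $A'\subsetneq A$. So the geometric $A$-fixed points of elliptic cohomology vanish, by \cite[\S6.2]{KP}. We will not use this remark.
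\end{rem}

\section{Spherical sheaves with elliptic coefficients}\label{sec:sph}

In this section we define $\Sph(U)$ and its convolution product, and show that it is generated by objects with even mapping spectra. The main result is Proposition~\ref{prop:ff}, which recovers maps between these objects from their global cohomology.

\subsection{Sheaves on orbit spaces}

For a $K$-space $X$, applying $\cE_U$ to invariant open subsets gives a sheaf of $E_\infty$-rings $\cO_X$ on $X/K$. Its stalk at an orbit $K/A$ is $\cE_U(K/A)$. Let $\Shv_U(X)$ be the category of $\cO_X$-modules.

The space $X/K$ is locally compact and of finite dimension, so equivalences are detected on stalks. The restriction of $\cO_X$ to a locally closed invariant subset $Z$ is $\cO_Z$. We therefore have the usual recollement for open and closed subsets, and proper direct images commute with restriction to $Z$. Sheaves on $\Gr$ are always supported on a finite union of $G[[t]]$-orbits.

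Let $j_\lambda\colon\Gr^\lambda\to\Gr$ be the orbit of $t^\lambda$. It retracts equivariantly onto $K/L_\lambda$, where $L_\lambda$ is the centralizer of $\lambda$.

\begin{defn}\label{def:sph}
The \textbf{spherical category} $\Sph(U)$ is the subcategory of $\Shv_U(\Gr)$ generated by the objects $j_{\lambda!}\cO_{\Gr^\lambda}$.
\end{defn}

\begin{defn}\label{def:test}
A \textbf{test variety} is a smooth projective variety $X$ with an action of $G[[t]]\rtimes\Gm$ and an equivariant map $f\colon X\to\Gr$. We require that $X^T$ is finite and that all $T$-weights of the tangent spaces at these points are roots. Put
\[
P_X=f_*\cO_X,\qquad X^\lambda=f^{-1}(\Gr^\lambda),\qquad F_\mu=f^{-1}(t^\mu).
\]
\end{defn}

Let $I$ be the Iwahori subgroup. Inducing a Bott--Samelson resolution of $\overline{\Gr^\lambda}$ from $I$ to $G[[t]]$ gives a test variety $X(\lambda)$ with image $\overline{\Gr^\lambda}$. Test varieties are closed under disjoint unions and twisted products.

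\begin{lem}\label{lem:BB}
A test variety $X$ has a paving in which each $X^\lambda$ is a union of cells. Each fibre $F_\mu$ is paved, and $\Ell_T(X)\to\Ell_T(F_\mu)$ is surjective.
\end{lem}

\begin{proof}
Choose a generic cocharacter of $T\times\Gm$ whose attracting cells in $\Gr$ are the $I$-orbits. Its attracting cells in $X$ form a paving \cite{BB}. The preimage of each $I$-orbit is a union of cells.

Now conjugate the cocharacter by $t^\mu$, keeping it generic. The attracting cell of $t^\mu$ in $\Gr$ becomes a point. So $F_\mu$ is a closed union of cells of the new paving. The relative cohomology of $(X,F_\mu)$ is then even, which gives surjectivity.
\end{proof}

\subsection{Parity objects and convolution}

We identify $\Gr$ with the group of based polynomial loops in $K$, on which $K$ acts by conjugation \cite{PS}. Let $m$ be its multiplication. As a $K$-space over $\Gr$, the twisted product of test varieties $X$ and $Y$ is $X\times Y$, mapping to $\Gr$ through $m$. Define $P*Q=m_*(P\boxtimes Q)$. Here $P\boxtimes Q$ is the tensor product of the pullbacks to the ringed space $(\Gr\times\Gr)/K$.

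\begin{prop}\label{prop:par}
Let $X$ and $Y$ be test varieties.
\begin{enumerate}
\item The $\cE_U(\Gr^\lambda)$-module $\cE_U(X^\lambda)$ is finite projective, and
\[
j_\lambda^*P_X\simeq\cO_{\Gr^\lambda}\otimes_{\cE_U(\Gr^\lambda)}\cE_U(X^\lambda).
\]
\item The objects $P_X$ lie in $\Sph(U)$ and generate it.
\item The $R_U$-module $\Hom(P_X,P_Y)$ is finite projective and compatible with base change in $U$.
\item The product $*$ makes $\Sph(U)$ monoidal, with $P_X*P_Y\simeq P_{X\times Y}$. Global sections form a monoidal functor.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The map $X^\lambda\to\Gr^\lambda$ is an equivariant fibre bundle. Its restriction to $K/L_\lambda$ is $K\times_{L_\lambda}F_\lambda$. Projectivity follows from Lemmas~\ref{lem:levi} and~\ref{lem:BB}. For a finite $K$-complex $Z$ over $\Gr^\lambda$, Lemma~\ref{lem:levi} also gives
\begin{equation}\label{eq:kunneth}
\cE_U(X^\lambda)\otimes_{\cE_U(\Gr^\lambda)}\cE_U(Z)\simeq\cE_U(X^\lambda\times_{\Gr^\lambda}Z).
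\end{equation}
Taking $Z$ to be an orbit proves the formula on stalks.

(2) The sheaf $P_X$ is a finite extension of the sheaves $j_{\lambda!}j_\lambda^*P_X$, which lie in $\Sph(U)$ by (1). For $X=X(\lambda)$, the projective module in (1) has positive rank everywhere. So $j_{\lambda!}\cO$ is a retract of a finite sum of copies of $j_{\lambda!}j_\lambda^*P_X$. Induction on $\lambda$ finishes the proof.

(3) By recollement and (1), the mapping spectrum has a finite filtration with graded pieces
\begin{equation}\label{eq:piece}
\Hom(j_\lambda^*P_X,j_\lambda^!P_Y)=\Hom_{\cE_U(\Gr^\lambda)}\bigl(\cE_U(X^\lambda),\Gamma(j_\lambda^!P_Y)\bigr).
\end{equation}
The module $\Gamma(j_\lambda^!P_Y)$ is the cohomology of $Y$ with supports in $Y^\lambda$. After base change to $B_U^0$ it is filtered by the Thom modules of the normal bundles of the cells of $Y^\lambda$. By (T2) it is finite projective over $R_U$. By (1) the same holds for \eqref{eq:piece}. All these modules are compatible with base change.

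(4) Applying \eqref{eq:kunneth} twice on stalks shows that $P_X\boxtimes P_Y$ is the direct image of $\cO_{X\times Y}$. The same holds for more factors.

Consider pairs $(Z,P)$, where a morphism $(Z,P)\to(Z',Q)$ is a map $f\colon Z\to Z'$ together with a map $Q\to f_*P$. These pairs form a symmetric monoidal category under $\boxtimes$, lying over $K$-spaces. Pull it back along the associative monoid $\Gr$. This gives the operations $m_*(P_1\boxtimes\dots\boxtimes P_n)$, with coherent comparison maps between their iterates. The comparison maps are equivalences on the objects $P_X$, by the previous paragraph. By (2) they are equivalences on $\Sph(U)$. The assertion about global sections follows in the same way from the homomorphism $\Gr\to\mathrm{pt}$ and Lemma~\ref{lem:levi}.
\end{proof}

\subsection{Global cohomology}

Let $Z$ run over the finite closed unions of $G[[t]]$-orbits. These are paved by $I$-orbits. Hence $\colim_Z\Ell_U(Z)^\vee$ is a flat $\cO(U)$-module, and it is a Hopf algebra under the Pontryagin product. Over $S^\circ$ it becomes the group algebra of $\Gr^T=\Lambda$. So it is commutative and cocommutative. As $U$ varies, its spectrum is a flat affine group scheme $J^\tp$ over $\fM$, with a $W$-equivariant isomorphism
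\[
J^\tp\times_\fM S^\circ\cong\dT\times S^\circ .
\]
For a test variety $X$, the module $\Ell_U(X)$ over $\Ell_U(Z)$, with $Z$ large, is a representation of $J^\tp$. Convolution corresponds to the tensor product of representations.

The next proof adapts Ginzburg's argument \cite{Gi1}.

\begin{prop}\label{prop:ff}
For test varieties $X$ and $Y$ the map
\[
\pi_0\Hom(P_X,P_Y)\longrightarrow\Hom_{J^\tp}(\Ell_U(X),\Ell_U(Y))
\]
is bijective.
\end{prop}

\begin{proof}
For a locally closed union of orbits $i\colon Z\to\Gr$ put
\[
A(Z)=\pi_0\Gamma(i^*P_X),\qquad B(Z)=\pi_0\Gamma(i^!P_Y),\qquad C(Z)=\pi_0\Hom(i^*P_X,i^!P_Y).
\]
By Lemma~\ref{lem:BB} and the proof of Proposition~\ref{prop:par}(3), these are finite projective $\cO(U)$-modules, and the corresponding odd groups vanish. The first two are representations of $J^\tp$. Over $S^\circ$ their weights lie in $Z\cap\Lambda$. We show that $C(Z)\to\Hom_{J^\tp}(A(Z),B(Z))$ is bijective for closed $Z$, by induction on the number of orbits.

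Write $Z=Z'\sqcup O$, where $O=\Gr^\lambda$ is open in $Z$. The map $A(Z)\to A(Z')$ is surjective. We have exact sequences
\begin{gather*}
0\to B(Z')\to B(Z)\to B(O)\to0,\\
0\to C(Z')\to C(Z)\to\Hom_{\Ell_U(O)}(A(O),B(O))\to0 .
\end{gather*}
Let $\phi\colon A(Z)\to B(Z)$ be equivariant. Over $S^\circ$ it preserves weight spaces. So at the generic points of $U$ it induces an $\Ell_U(O)$-linear map $\phi_O$ from $A(O)$ to $B(O)$. If $\phi$ comes from $c\in C(Z)$, then $\phi_O$ is the image of $c$ in the second sequence. Injectivity follows by induction.

For surjectivity, note that $\phi_O$ sends the image of $A(Z)$ into $B(O)$. This image generates $A(O)$ as an $\Ell_U(O)$-module. Indeed, consider
\[
\Ell_U(O)\otimes_{\cO(U)}\Ell_U(X)\longrightarrow A(O).
\]
Base change along the faithfully flat map $\Ell_U(O)\to\cO(S_U)$ turns it into $\Ell_T(X)\to\Ell_T(F_\lambda)$, by Lemma~\ref{lem:levi}. This is surjective by Lemma~\ref{lem:BB}. Hence $\phi_O$ maps all of $A(O)$ into $B(O)$.

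After subtracting an element of $C(Z)$ we may assume that $\phi_O=0$. Then $\phi$ takes values in $B(Z')$. It vanishes on the kernel of $A(Z)\to A(Z')$, because the weights of that kernel lie in $O$ and $B(Z')$ is torsion free. By induction $\phi$ comes from $C(Z')$.
\end{proof}

\section{Comparison of spherical sheaves and perfect complexes}\label{sec:comp}

In this section we identify $J^\tp$ with $J$. Each $\Ell_U(X)$ then becomes a vector bundle on $\cY_U^\reg$. We show that it extends to a tilting bundle on $\cY_U$, and that these bundles generate. The theorems follow.

\subsection{Regular centralizers}

\begin{prop}\label{prop:J}
The identifications of $J^\tp$ and $J$ with $\dT$ over $S^\circ$ extend to an isomorphism $J^\tp\cong J$ over $\fM$.
\end{prop}

\begin{proof}
By flatness, the pullbacks of the two coordinate rings to $S$ are subsheaves of the direct image of $\cO_{S^\circ}[\Lambda]$. We check that they agree in a chart at $x$.

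The fixed locus of $A_x$ in $\Gr$ is the affine Grassmannian $\Gr_x$ of $G_x$. By Lemma~\ref{lem:lattice}, $J^\tp|_{S'}$ is the pullback along $q$ of $\Spec H_*^T(\Gr_x)$.

The group $J|_{S'}$ is commutative, so it is canonically the automorphism group of any section of the gerbe $\cY^\reg\times_\fM S'$. By Corollary~\ref{cor:chart} and (A1), the map $e+q\colon S'\to\dg_x$ gives such a section. So $J|_{S'}$ is the centralizer of $e+q$. Over $S^\circ$ the element $e+q$ is conjugate to $q$ under the unipotent radical of the Borel subgroup. Hence the identification of this centralizer with $\dT$ is the projection from the Borel subgroup. The two subsheaves now agree by Proposition~\ref{prop:YZ}.

The resulting isomorphism over $S$ is $W$-equivariant over $S^\circ$. The scheme $S\times_\fM S$ is flat over $S$, and it restricts to $W\times S^\circ$ over $S^\circ$. So the isomorphism respects the descent data.
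\end{proof}

Let $\iota\colon\cY^\reg=BJ\to\cY$ be the inclusion. For a test variety $X$, the representations $\Ell_U(X)$ form a vector bundle on $BJ$. Let $\cV_X$ be its underived direct image under $\iota$. This sheaf is coherent, because $\cY$ is regular and the complement of $\cY^\reg$ has codimension at least $2$. For the same reason, $\iota^*$ is fully faithful on vector bundles.

\subsection{Tilting bundles}

For a chart at $x$ let $\widehat\cO_x$ be the completion of the strict henselization of $S'$ at $x'$. It is flat over $\fM$. It is an algebra over $\mathbb O=\Z_p$ if $x$ has characteristic $p>0$, and over $\mathbb O=\Q$ otherwise. Put
\[
\widehat\cY_x=\cY\times_\fM\Spec\widehat\cO_x\cong[\dg_x/\dG_x]\times_{\fc_x}\Spec\widehat\cO_x .
\]
A representation $V$ of $\dG_x$ on a finite free $\mathbb O$-module defines a bundle $V\otimes\cO$ on this stack.

\begin{defn}\label{def:tilt}
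A vector bundle on $\cY_U$ is \textbf{tilting} if it has the following property at every closed point of $S_U$, with image $x\in S$. Its pullback to $\widehat\cY_x$ is a retract of $V\otimes\cO$ for some tilting module $V$.
\end{defn}

We fix one chart at each $x$ in this definition. Theorem~\ref{thm:B} shows that the choice does not matter.

\begin{prop}\label{prop:tilt}
The sheaf $\cV_X$ is a vector bundle. Its pullback to $\widehat\cY_x$ is $V\otimes\cO$ for a tilting module $V$. Every indecomposable tilting module for $\dG_x$ is a summand of such a $V$, for a suitable $X$.
\end{prop}

\begin{proof}
The variety $X_x$ is smooth and projective, and $X_x\to\Gr_x$ is $G_x[[t]]$-equivariant. Its fibres over the points $t^\mu$ are paved, by Lemma~\ref{lem:BB}. So the direct image of the ordinary constant sheaf $\mathbb O$ is a parity complex. By (A3) it is a sum of shifts of perverse sheaves which correspond to tilting modules. Let $V$ be the sum of these modules.

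By Lemma~\ref{lem:lattice} and Proposition~\ref{prop:YZ}, $\Ell_U(X)\otimes\widehat\cO_x$ is the restriction of $V\otimes\widehat\cO_x$ to the centralizer of $e+q$. The sections $\kappa$ and $e+q$ are isomorphic over $\widehat\cO_x$, because $J$ is smooth and the ring is strictly henselian. Hence $\cV_X$ and $V\otimes\cO$ agree on the regular locus of $\widehat\cY_x$.

The functor $\iota_*$ commutes with flat base change. Both sheaves are therefore the direct images of their restrictions to the regular locus, and they agree on $\widehat\cY_x$. This holds for every closed point $x$. By flat descent $\cV_X$ is locally free.

Let $\mu$ be dominant for $G_x$, and let $\lambda\in W\mu$ be dominant for $G$. The orbit $\Gr_x^\mu$ is a connected component of the fixed locus of $A_x$ in $\Gr^\lambda$. So it is open in $\overline{\Gr^\lambda}\cap\Gr_x$. It lies in the image of $X(\lambda)_x$, since the fibre of $X(\lambda)$ over $t^\mu$ has a $T$-fixed point. Thus the parity sheaf attached to $\mu$ is a summand for $X=X(\lambda)$.
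\end{proof}

\begin{cor}\label{cor:ext}
Tilting bundles on $\cY_U$ have no higher $\Ext$ groups. They are exactly the retracts of the bundles $\cV_X|_{\cY_U}$.
\end{cor}

\begin{proof}
Cohomology commutes with flat base change to $\widehat\cO_x$. The first assertion thus reduces to the vanishing of
\[
H^i\bigl(\dG_x,\cO(\dg_x)\otimes V^*\otimes V'\bigr)\otimes_{\cO(\fc_x)}\widehat\cO_x
\]
for $i>0$ and tilting modules $V,V'$. This is (A2).

For a vector bundle $\cV$ on $\cY_U$, let $\mathfrak a(\cV)\subset\cO(U)$ be the set of functions whose action on $\cV$ factors through some $\cV_X$. It is an ideal, because test varieties are closed under disjoint unions. Suppose that $\cV$ satisfies the condition of Definition~\ref{def:tilt} at $x$. By Proposition~\ref{prop:tilt}, there is an $X$ such that the identity lies in the image of
\[
\Hom(\cV_X,\cV)\otimes\Hom(\cV,\cV_X)\longrightarrow\End(\cV)
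\]
after base change to $\widehat\cO_x$. By faithful flatness the same holds over the corresponding local ring of $U$. So $\mathfrak a(\cV)$ does not vanish at that point. If $\cV$ is tilting, it follows that $\mathfrak a(\cV)$ is the unit ideal.
\end{proof}

\begin{lem}\label{lem:gen}
\'Etale locally on $U$, every perfect complex on $\cY_U$ lies in the subcategory generated by the bundles $\cV_X$.
\end{lem}

\begin{proof}
We may work in a chart at $x$. Then $\cY_U=[Y/\dG_x]$, where $Y=\dg_x\times_{\fc_x}U$ is affine and \'etale over $\dg_x$. It is enough to treat a coherent sheaf $\mathcal F$.

Since $Y\to\dg_x$ is \'etale and separated, $\mathcal F$ is a summand of $\cO(Y)\otimes_{\cO(\dg_x)}\mathcal F$. This module has a finite Koszul resolution with terms
\[
\cO(Y)\otimes_k\bigl({\textstyle\bigwedge^i}\dg_x^*\otimes_k\mathcal F\bigr).
\]
Every representation is the union of its finitely generated subrepresentations. So the resolution is a filtered union of subcomplexes with terms $\cO(Y)\otimes_kV^i$, with $V^i$ finitely generated. The groups $\Ext^j(\mathcal F,-)$ commute with filtered colimits of uniformly bounded complexes. Hence $\mathcal F$ is a retract of one of these subcomplexes in the derived category.

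Since $k$ is regular, induction on highest weights shows that each $V^i$ lies in the subcategory generated by finitely many Weyl modules. By (A2) it lies in the subcategory generated by finitely many tilting modules defined over $\Z$. The proof of Corollary~\ref{cor:ext} shows that the associated bundles are retracts of bundles $\cV_X$ over a neighbourhood of $x$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The first sentence is Proposition~\ref{prop:par}. By Propositions~\ref{prop:ff}, \ref{prop:J} and~\ref{prop:tilt},
\[
\pi_0\Hom(P_X,P_Y)=\Hom_{\cY_U^\reg}(\cV_X,\cV_Y)=\Hom_{\cY_U}(\cV_X,\cV_Y).
\]
The functor $P_X\mapsto\cV_X$ is monoidal on the regular locus. It is therefore monoidal on $\cY_U$, since $\iota^*$ is fully faithful on vector bundles. By Corollary~\ref{cor:ext} it identifies the homotopy category $h\Par(U)$ with the category of tilting bundles, and these have no higher $\Ext$ groups.

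The functor thus extends to a fully faithful, exact, monoidal functor
\begin{equation}\label{eq:main}
\Perf(h\Par(U))\longrightarrow\Perf(\cY_U).
\end{equation}
The source is the category of perfect modules over the additive category $h\Par(U)$. It is an \'etale sheaf in $U$, by descent for perfect modules and Proposition~\ref{prop:par}(3). The target is also a sheaf. By Lemma~\ref{lem:gen} the functor \eqref{eq:main} is locally essentially surjective. So it is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Define $\Sph^\cn(U)$ to be the stable envelope of the additive $\infty$-category $\Par(U)$. In other words, it is the category of perfect modules over the spectral category with objects $P_X$ and mapping spectra $\tau_{\ge0}\Hom(P_X,P_Y)$. It is monoidal by Day convolution and linear over $\tau_{\ge0}R_U$. It is an \'etale sheaf, as before.

Each $\Hom(P_X,P_Y)$ is finite projective over $R_U$, and $R_U$ is flat over $R$. So base change from $\tau_{\ge0}R$ to $R$ takes its connective cover back to $\Hom(P_X,P_Y)$. Base change to $k$ takes it to $\pi_0\Hom(P_X,P_Y)$. The first equivalence now follows from Proposition~\ref{prop:par}(2). The second is \eqref{eq:main}. Finally, $\kappa^*\cV_X=\Ell_U(X)$ by construction.
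\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The functor $P_X\mapsto\cV_X$ depends only on $\kappa$; the charts were used only to verify its properties. The section $\kappa$ is defined over $\mathcal M_{\mathrm{ell}}[1/N]$, so the equivalences glue. By Theorem~\ref{thm:B}, the sheaf of spectra $U\mapsto\Hom(P_X,P_Y)$ is even. Its $\pi_{2t}$ is the derived direct image under $\chi$ of $\cV_X^\vee\otimes\cV_Y\otimes\omega^t$. This identifies the descent spectral sequence.
\end{proof}

\begin{ex}
Let $G=GL_n$, and regard $\cY$ as the stack of coherent sheaves of length $n$ on $E$. Let $X=\mathbb P^{n-1}$ be the orbit of $(1,0,\dots,0)$. Then $\Ell_U(X)$ is the ring of functions on the universal divisor $D$, and $J$ is its group of units, acting by multiplication. So $\cV_X$ is the tautological bundle $\mathcal F\mapsto H^0(E,\mathcal F)$.
\end{ex}

\appendix
\section{Reminder on ordinary coefficients}\label{app}

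Fix a closed point $x\in S$, and let $p$ be a prime which is not invertible in $k$. Then $p$ is good for $\Phi_x$. Neither $\Lambda/\Z\Phi_x^\vee$ nor $X^*(T)/\Z\Phi_x$ has $p$-torsion, and $\dg_x$ has a perfect invariant form. Thus $\dG_x$ has a central \'etale cover which satisfies the standard hypotheses of \cite{Ja2}. We use the following known results.

\begin{enumerate}
\item[(A1)] We have $\dg_x/\!/\dG_x=\fc_x$. This scheme is smooth, and the maps $\ft\to\fc_x$ and $\dg_x\to\fc_x$ are flat. The smooth locus of the second map is the set $\dg_x^\reg$ of regular elements, whose complement has codimension at least $2$. The stack $[\dg_x^\reg/\dG_x]$ is a gerbe over $\fc_x$ under a smooth affine commutative group scheme. If $e$ is a sum of generators of the simple root spaces, then $e+h$ is regular for all $h\in\ft$. If no root vanishes at $h$, the centralizer of $h$ is $\dT$. See \cite{Dem}, \cite[\S7]{Ja2} and \cite[\S\S3--4]{Ri}. Flatness and smoothness over the base are checked on fibres.

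\item[(A2)] Tensor products and duals of tilting modules are tilting, and $\cO(\dg_x)$ has a good filtration. Hence $H^i(\dG_x,\cO(\dg_x)\otimes V)=0$ for $V$ tilting and $i>0$. Each Weyl module over $\Z$ lies in the subcategory generated by tilting modules over $\Z$. See \cite[II.4.21--22, II.B, II.E]{Ja1}.

\item[(A3)] An equivariant parity complex on $\Gr_x$ with coefficients in $\mathbb O$ is a sum of shifts of indecomposable parity sheaves, which are indexed by the dominant coweights \cite{JMW1}. These sheaves are perverse. Under the geometric Satake equivalence \cite{MV} they correspond to the indecomposable tilting modules \cite{JMW2,MR}. The statement over $\Z_p$ follows from that over $\mathbb F_p$ by modular reduction \cite[\S2.5]{JMW1}.
\end{enumerate}

The last statement is due to Yun and Zhu when the derived group is almost simple. We indicate how their results give the form we need. Coefficients are $\Z[1/N]$ in cases (I) and (II), and $\Q$ in case (III); they may be extended to $k$ or to $\mathbb O$. Let $\check B\subset\dG_x$ be the Borel subgroup.

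\begin{appprop}\label{prop:YZ}
The group scheme $\Spec H_*^T(\Gr_x)$ over $\ft$ is isomorphic to the centralizer of the section $h\mapsto e+h$. This centralizer lies in $\check B$, and its projection to $\dT$ is induced by the inclusion $\Lambda\subset\Gr_x$. Let $\mathcal F_V$ be the perverse sheaf corresponding to a representation $V$ on a finite free module. Then $H_T^*(\Gr_x,\mathcal F_V)$ is the restriction of $V\otimes\cO(\ft)$ to the centralizer.
\end{appprop}

\begin{proof}
By \cite[\S\S2--3]{YZ} there is a tensor isomorphism $H_T^*(\Gr_x,\mathcal F_V)\cong V\otimes\cO(\ft)$. Under it, $\Spec H_*^T(\Gr_x)$ acts through a homomorphism $\sigma$ to $\check B\times\ft$, which has the stated projection to $\dT$.

Restrict the basic line bundle from $\Gr$ to $\Gr_x$; for $GL_n$ take the determinant bundle. With a suitable sign, its equivariant Chern class restricts to the linear form $(\mu,-)$ at $t^\mu$. This is additive in $\mu$, so the class is primitive. Thus $\sigma$ maps it to a section of $\Lie\check B$. For degree reasons this section is $h\mapsto e+h$, with $e$ in the sum of the simple root spaces. By \cite[Proposition 5.6]{YZ}, applied to each simple factor of $G_x$, the coefficient of a simple root $\alpha^\vee$ in $e$ is $\pm(\alpha^\vee,\alpha^\vee)/2$. This is a unit.

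The source of $\sigma$ is commutative, so $\sigma$ factors through the centralizer of $e+h$. Both groups are flat and affine over $\ft$, by (A1). The map between them is an isomorphism away from the root hyperplanes, by localization to fixed points. It is an isomorphism in characteristic zero by \cite{Gi2,BFM,YZ}. These two loci contain every point of $\ft$ of codimension at most $1$. A flat module over a normal domain is the intersection of its localizations at such points. So the map is an isomorphism.
\end{proof}

\end{document}
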